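\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{examples}{Examples}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title{Smith Theory in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic $p$ every smooth affine variety is the fixed point scheme of an action of $\mu_p$ on an affine space. This determines the fixed point schemes on affine spaces of all non-smooth linearly reductive group schemes. We also find all the affine group schemes that can act freely on an affine space.
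\end{abstract}

\maketitle

\section{Introduction}

Peter Symonds proved in \cite{symonds} that if a finite $\ell$--group acts on an affine space over an algebraically closed field of characteristic $p\ne \ell$, then the fixed locus has the mod--$\ell$ cohomology of an affine space (see also \cite{serre}). Nothing of the kind can hold for $\Z/p$, which translates a line. The natural substitute for $\Z/p$ is the group scheme $\mu_p$, which is linearly reductive, and Tatsuji Kambayashi conjectured in \cite{kambayashi} that an action of a linearly reductive group on affine space has a fixed point and can be linearized. Non-linearizable actions have since been found \cite{schwarz, asanuma94}, and the recent counterexamples to cancellation \cite{openai, adww} give more, but all of these have fixed points. It is easy to make $\mu_p$ fix exactly two points of a line. Which fixed loci occur, and whether there need be a fixed point at all, do not seem to have been determined.

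We answer both questions. \emph{Every} smooth affine scheme is the fixed point scheme of an action of $\mu_p$ on an affine space (Theorem \ref{main}), and the same holds for every linearly reductive group scheme that is not smooth (Theorem \ref{linred}). Smoothness of the fixed point scheme is necessary, so this is a classification up to isomorphism. It can be compared with the converse to Smith Theory for finite complexes due to Lowell Jones \cite{jones}, except that here no cohomological condition remains. We also show that an affine group scheme acts freely on some affine space if and only if it has no element of prime order $\ell \ne p$ (Theorem \ref{free}), so the obstruction found in \cite{symonds} is the only one. For $\mu_p$ the plane is enough. Finally, there is a consequence in characteristic zero: any smooth affinoid with good reduction is the fixed locus of an automorphism of order $p$ of a $p$--adic polydisc (Corollary \ref{disc}). We do not determine the fixed loci of the smooth linearly reductive groups, to which Smith Theory does apply.

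\section{Group schemes}

Throughout, $k$ is a field of characteristic $p>0$, schemes over $k$ are of finite type and group schemes are affine. An action on an affine space is never assumed to be linear.

If $G$ acts on an affine scheme $X$ then the fixed point scheme $X^G$ is the closed subscheme whose points in a $k$--algebra $S$ are those that are fixed by $G(S')$ for every $S$--algebra $S'$. The action is free if $G(S)$ acts freely on $X(S)$ for every $S$.

Recall that $G$ is linearly reductive if taking invariants is exact on its representations. In that case $X^G$ is smooth whenever $X$ is \cite[A.8.10]{cgp}. When $k$ is algebraically closed, Nagata's theorem says that $G$ is linearly reductive if and only if $G^0$ is diagonalizable and $G/G^0$ has order prime to $p$ \cite[IV, \S3, 3.6]{dg}.

An action of $\mu_q$ on $\Spec A$ is the same thing as a $\Z/q$--grading of $A$. The ideal of the fixed point scheme is generated by the homogeneous elements of non-zero degree. In particular, every function on the fixed point scheme is the restriction of an invariant function.

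\begin{examples}
\begin{enumerate}
\item If $G$ is not linearly reductive then there is a surjection of representations $\pi\colon E\to k$ with $\pi(E^G)=0$. Given polynomials $f_1,\dots,f_c$ on $\A^n$ with zero scheme $F$, the equations $\pi(\omega_i)=f_i(z)$ define a $G$--stable affine space in $\A^n\times E^c$. Its fixed point scheme is $F\times (E^G)^c$. So for these groups any affine scheme occurs, up to a product with an affine space. The case when $F$ is empty is the construction of Kraft and Popov \cite{kp}.
\item An infinitesimal group scheme preserves every open subscheme. Thus the scaling action of $\mu_p$ on $\mathbb P^1$ restricts to the affine line $\mathbb P^1\smallsetminus\{1\}$, where it has two fixed points.
\end{enumerate}
\end{examples}

We will need a matrix version of the second example.

\begin{lemma}\label{idem}
There is an action of $\mu_p$ on the affine space $\Mat_n\times\Mat_n\times\A^n$ with fixed point scheme
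\[ Q=\{(e,m,v) : e^2=e,\ em=me,\ ev=0\}. \]
\end{lemma}

\begin{proof}
If $\lambda\in\mu_p(S)$ then $\lambda-1$ is nilpotent, so $j=j(\lambda,e)=1+(\lambda-1)e$ is invertible for any $e\in \Mat_n(S)$. It commutes with $e$. Set
\[ \lambda\cdot(e,m,v)=(\lambda e j^{-1},\ jmj^{-1},\ jv). \]
This is an action, because
\[ j(\lambda',\lambda ej^{-1})\,j(\lambda,e)=j(\lambda,e)+(\lambda'-1)\lambda e=j(\lambda'\lambda,e). \]
A point is fixed by $\lambda$ exactly when $\lambda-1$ annihilates $e^2-e$, $em-me$ and $ev$. For the universal point $\lambda\in S[\lambda]/(\lambda^p-1)$, the element $\lambda-1$ is part of an $S$--basis, so these three expressions must vanish.
\end{proof}

The next lemma is the simplest instance of our method. We modify a linear action along a coordinate subspace that is not stable under the group, but whose Frobenius thickening is.

\begin{lemma}\label{plane}
If $q$ is a power of $p$ then $\mu_q$ acts freely on $\A^2$.
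\end{lemma}

\begin{proof}
Grade $R=k[x,y]$ by $\Z/q$, with $x$ and $y$ in degree $1$, and put $u=x-y^2$. Then $R=k[u,y]$, and $u^q=x^q-y^{2q}$ has degree $0$.

Let $I$ be the homogeneous ideal $(x-y,\ y^q-1)$. The image $y(1-y)$ of $u$ in $R/I=k[y]/(y-1)^q$ generates the maximal ideal, so $k[u]/(u^q)\to R/I$ is an isomorphism. Hence $I=(u^q,\ y-\varphi(u))$ for some polynomial $\varphi$. The graded subring
\[ A=R[I/u^q]=k[u,v], \qquad v=(y-\varphi(u))/u^q, \]
of $R[1/u^q]$ is therefore a polynomial ring in two variables.

Now $y^q-1\in u^qA\subseteq (x,y)A$, so $x$ and $y$ generate the unit ideal of $A$. Thus $\Spec A$ maps equivariantly to $\Spec R\smallsetminus\{0\}$, on which $\mu_q$ acts freely.
\end{proof}

\begin{remark}
The ring $A$ is an affine modification in the sense of \cite{kz}. For $q=2$ the action corresponds to the nowhere vanishing vector field
\[ D=(1+u+u^2+u^4v^2)\,\partial_u+(1+v+u^2v^2)\,\partial_v, \]
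which satisfies $D^2=D$. There is no free action of $\mu_p$ on $\A^1$, since a nowhere vanishing vector field there has $D^p=0$.
\end{remark}

\section{Equations}

No group acts in this section. By a \emph{system} over a ring $R$ we mean a pair $(A,h)$, where $A$ is a polynomial ring over $R$ in finitely many variables and $h$ is a column with entries in $A$. We write $(h,t)$ for the column obtained by appending a column $t$ to $h$.

A \emph{stable transform} of $(A,h)$ is a system of the form
\[ (A[t,w],\ B\,\Phi(h,t)), \]
where $t$ and $w$ are columns of new variables, $\Phi$ is an $R$--algebra automorphism of $A[t,w]$ and $B$ is an invertible matrix over $A[t,w]$. A stable transform of a stable transform is again one. If $R$ is itself a polynomial ring over $k$ then a stable transform over $R$ is also one over $k$.

We call $(A,h)$ \emph{rectifiable} over $R$ if, for some invertible matrix $B$ over $A$, the entries of $Bh$ are part of a set of variables for $A$ over $R$. This property is inherited by stable transforms.

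Our main tool is the following approximation lemma. The commutator in its proof is of a kind used in the study of stable coordinates and stable tameness; see \cite{bbe} and \cite[Theorem 4.1]{bew}.

\begin{lemma}\label{approx}
Let $(A,h)$ be a system over $R$, with $h$ of length $c$, and let $\fb$ be a finitely generated ideal of $R$. Suppose that the Jacobian matrix $J$ of $h$ has rank $c$ at every prime of $A$ that contains $\fb$ and the entries of $h$. If $h'\equiv h \pmod{\fb}$ and $N\ge 1$, then there is a stable transform $(A[t,w],h'')$ of $(A,h)$ such that
\[ h''\equiv (h',t) \pmod{\fb^N}. \]
\end{lemma}

\begin{proof}
It is enough to show that, given $i\ge1$, $\epsilon\in\fb^i$ and $v\in A^c$, there is a stable transform with
\begin{equation}\label{step}
h''\equiv (h+\epsilon v,\ t)\pmod{\fb^{i+1}}.
\end{equation}
For such a transform is congruent to $(h,t)$ modulo $\fb$, so it still satisfies the hypothesis on the Jacobian. If $h'\equiv h\pmod{\fb^i}$ then $h'-h$ is a finite sum of terms $\epsilon v$, and we can deal with these one at a time, appending the new variables $t$ to $h'$ as we go. We reach a congruence modulo $\fb^{i+1}$ and continue by induction on $i$.

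Write $A=R[z_1,\dots,z_n]$. By hypothesis, $J$ is surjective modulo $\fb$ and the entries of $h$, so
\[ v\equiv J\xi+ah \pmod{\fb} \]
for some $\xi\in A^n$ and $a\in\Mat_c(A)$. Let $t$ be a column of $c$ new variables, and perform four block row operations on $(h,t)$:
\begin{enumerate}
\item add $a$ times the first block to the second;
\item add $\epsilon$ times the second block to the first;
\item subtract $a$ times the first block from the second;
\item subtract $\epsilon$ times the second block from the first.
\end{enumerate}
With $\eta=a(t+ah)$, the result is
\[ h_1=(h+\epsilon ah+\epsilon^2\eta,\ t-\epsilon\eta). \]

Let $Z=(z,t)$ be the column of variables of $A[t]$, let $\Xi(Z)=(\xi,\eta)$, and let $w$ be a column of new variables of the same length as $Z$. Make the three substitutions
\[ Z\mapsto Z+\epsilon w,\qquad w\mapsto w+\Xi(Z),\qquad Z\mapsto Z-\epsilon w \]
in succession, each one fixing the other variables. Together they give an automorphism $\Phi$ of $A[t,w]$ with
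\[ \Phi(Z)=Z+\epsilon\,\Xi(Z-\epsilon w)\equiv Z+\epsilon\,\Xi(Z)\pmod{\epsilon^2}. \]
Hence
\[ \Phi(h_1)\equiv(h+\epsilon J\xi+\epsilon ah,\ t)\pmod{\epsilon^2}. \]
Since $\epsilon^2\in\fb^{i+1}$, the stable transform $h''=\Phi(h_1)$ satisfies \eqref{step}.
\end{proof}

The next result can also be deduced from Asanuma's structure theorem for affine fibrations \cite{asanuma87}.

\begin{corollary}\label{stable}
Let $(A,h)$ be a rectifiable system over $R=k[u_1,\dots,u_c]$, and suppose that $h'\equiv h\pmod{(u_1,\dots,u_c)}$. Let $m\ge1$ and let $s_1,\dots,s_c$ be columns of new variables, each of the same length as $h$. Then
\[ C=A[s_1,\dots,s_c]\Big/\Big(h'+\sum_j u_j^ms_j\Big) \]
becomes a polynomial ring over $k$ after adjoining finitely many variables.
\end{corollary}

\begin{proof}
A rectifiable system satisfies the Jacobian hypothesis of \ref{approx}. Apply that lemma with $\fb=(u_1,\dots,u_c)$ and $N$ so large that $\fb^N\subseteq(u_1^m,\dots,u_c^m)$. We obtain a rectifiable system $(A[t,w],h'')$ with
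\[ h''=(h',t)+\sum_ju_j^mb_j \]
for certain columns $b_j$ over $A[t,w]$.

Lengthen each $s_j$ by new variables to a column $\tilde s_j$ of the same length as $h''$, and set
\[ C'=A[t,w,\tilde s_1,\dots,\tilde s_c]\Big/\Big((h',t)+\sum_ju_j^m\tilde s_j\Big). \]
The extra equations just eliminate $t$, so $C'$ is a polynomial ring over $C$.

On the other hand, choose an invertible matrix $B$ such that $T=Bh''$ is part of a set of variables for $A[t,w]$ over $R$. We can use the entries of the columns $\sigma_j=B(\tilde s_j-b_j)$ as variables in place of those of the $\tilde s_j$. The equations of $C'$ are then equivalent to $T+\sum_ju_j^m\sigma_j=0$. These eliminate $T$, so $C'$ is a polynomial ring over $R$.
\end{proof}

\section{Fixed points}

In this section $G=\mu_p$, and the field $k$ is still arbitrary of characteristic $p$.

\begin{theorem}\label{main}
Every smooth affine scheme over $k$ is isomorphic to the fixed point scheme of an action of $\mu_p$ on an affine space over $k$.
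\end{theorem}

The scheme need not be connected, nor of pure dimension. We will deduce the theorem from two propositions.

Suppose that $G$ acts on an affine space $M$. We say that a closed subscheme $F\subseteq M^G$ is a \emph{transverse section} of $M^G$ if it is the zero scheme of functions $g_1,\dots,g_c$ on $M^G$ whose differentials are linearly independent at every point of $F$.

\begin{proposition}\label{cut}
Any transverse section $F$ of $M^G$ is isomorphic to the fixed point scheme of an action of $G$ on an affine space.
\end{proposition}

\begin{proof}
Let $M=\Spec A$, and lift the $g_i$ to elements of $A$ of degree $0$.

\emph{Step 1. We may assume that the differentials of the $g_i$ are linearly independent at every common zero of the $g_i$ in $M$.}

Let $f_1,\dots,f_r$ be homogeneous elements of non-zero degree that generate the ideal of $M^G$. Adjoin to $A$ variables $v_{il}$ of degree $-\deg f_l$, and replace $g_i$ by $g_i+\sum_lf_lv_{il}$. This changes neither $M^G$ nor the restriction of $g_i$ to it. At a point where some $f_l$ is non-zero, independence follows by differentiating with respect to the $v_{il}$. The other points lie on $M^G\times\A^{cr}$. There the new $g_i$ are pulled back from $M^G$, so independence holds by hypothesis.

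\emph{Step 2. A rectifiable system close to $g$.}

Let $y=(y_1,\dots,y_c)$ be a column of new variables. The system $(A[y],\,g-y)$ is rectifiable over $k$. Regarded as a system over $k[y]$, it satisfies the hypothesis of \ref{approx} for $\fb=(y_1,\dots,y_c)$, by Step 1. Apply that lemma with $h'=g$ and $N=c+2p$. We obtain a system $(A[y,t,w],h)$, rectifiable over $k$, with
\[ h=(g,t)+\sum_{|I|=N}y^Ib_I \]
for certain columns $b_I$ over $A[y,t,w]$.

\emph{Step 3. Making the system invariant.}

Adjoin further variables $x_1,\dots,x_c$. Extend the grading of $A$ by putting the variables $t$ in degree $0$ and the variables $x$, $y$, $w$ in degree $1$. Set
\[ u_j=x_j-y_j^2. \]
As in \ref{plane}, $u_j^p$ has degree $0$.

Each monomial $y^I$ with $|I|=N$ is divisible by a product of at least $(N-c)/2=p$ factors of the form $y_j^2$. Replacing one of these by $x_j$ lowers the degree by $1$ and does not change the class modulo $(u_1,\dots,u_c)$. So for every $d\in\Z/p$ there is a non-constant monomial $m_{I,d}$ in $x$ and $y$, of degree $-d$, with
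\[ m_{I,d}\equiv y^I\pmod{(u_1,\dots,u_c)}. \]
Write $b_I=\sum_db_{I,d}$, where the entries of $b_{I,d}$ have degree $d$, and set
\[ \tilde h=(g,t)+\sum_{I,d}m_{I,d}\,b_{I,d}. \]
Then the entries of $\tilde h$ have degree $0$, and $\tilde h\equiv h\pmod{(u_1,\dots,u_c)}$.

\emph{Step 4. The action.}

For $1\le j\le c$ let $s_j$ and $s_j'$ be columns of new variables of degree $-1$, of the same length as $h$. Let $X$ be the closed subscheme of $\Spec A[x,y,t,w,s,s']$ defined by
\begin{equation}\label{X}
\tilde h+\sum_{j=1}^cu_j^p\,(x_js_j+y_js_j')=0.
\end{equation}
These equations have degree $0$, so $G$ acts on $X$.

The fixed point scheme of the ambient space is $M^G\times\Spec k[t]$. On it $x$ and $y$ vanish, so \eqref{X} reduces to $(g,t)=0$. Hence $X^G\cong F$.

Finally, forget the action. Use the $u_j$ as variables in place of the $x_j$, and the $s_j''=s_j'+y_js_j$ in place of the $s_j'$. Then \eqref{X} becomes
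\[ h'+\sum_ju_j^{p+1}s_j=0,\qquad\text{where}\quad h'=\tilde h+\sum_ju_j^py_js_j''. \]
The system $(A[u,y,t,w,s''],\,h)$ is rectifiable over $k[u]$, and $h'\equiv h$ modulo $(u_1,\dots,u_c)$. By \ref{stable}, $X\times\A^b$ is an affine space for some $b$. Let $G$ act on $\A^b$ by scalar multiplication. Then $(X\times\A^b)^G=X^G\cong F$.
\end{proof}

If the action on $M$ is linear then a transverse section has stably trivial tangent bundle. We use \ref{idem} to remove this restriction.

\begin{proposition}\label{section}
Every non-empty smooth affine scheme $F$ is isomorphic to a transverse section of $M^G$ for some action of $G$ on an affine space $M$.
\end{proposition}

\begin{proof}
Choose an idempotent matrix $e\in\Mat_n(\cO(F))$ whose kernel is isomorphic to the tangent bundle $T_F$. Let $Q$ be the fixed point scheme in \ref{idem}, which is smooth, and consider $\varphi=(e,0,0)\colon F\to Q$.

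Linearizing the equations of $Q$, we see that $\varphi^*T_Q$ consists of the triples $(d,m,v)$ with
\[ ed+de=d,\qquad em=me,\qquad ev=0. \]
With respect to the image and the kernel of $e$, the first condition says that $d$ is block off-diagonal and the second says that $m$ is block diagonal. Therefore
\[ \varphi^*T_Q\cong\cO_F^{\,n^2}\oplus T_F. \]

Combine $\varphi$ with a closed embedding $F\to\A^r$ to obtain a closed embedding $F\to Q\times\A^r$. Since $F$ is affine, its normal bundle $\mathcal N$ satisfies $\mathcal N\oplus T_F\cong\cO_F^{\,n^2+r}\oplus T_F$. Adding the image of $e$ to both sides shows that $\mathcal N\oplus\cO_F^{\,n}$ is free. Thus $F\times\{0\}$ has free normal bundle in $Q'=Q\times\A^r\times\A^n$, of rank $c-1$ say.

We now use a device of Mohan Kumar \cite{mk}. Let $I$ be the ideal of $F$ in $Q'$ and let $g_1,\dots,g_{c-1}\in I$ lift a basis of $I/I^2$. By Nakayama's Lemma there is a $b\in I$ with $(1-b)I\subseteq(g_1,\dots,g_{c-1})$. So, modulo these $g_i$, the element $b$ is an idempotent that generates $I$. Let $\tau$ be a new variable and put
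\[ g_c=b+(1-b)\tau. \]
Since $bg_c\equiv b$ modulo $(g_1,\dots,g_{c-1})$, we have $(g_1,\dots,g_c)=(I,\tau)$.

This is the ideal of $F\times\{0\}$ in $Q'\times\A^1$. Its conormal bundle is free of rank $c$ and is generated by the $g_i$, so their differentials are independent along $F$. Finally, $Q'\times\A^1=M^G$, where $M$ is the product of the space in \ref{idem} with an affine space on which $G$ acts trivially.
\end{proof}

\begin{proof}[Proof of \ref{main}]
The empty scheme is covered by \ref{plane}. For any other, combine \ref{section} and \ref{cut}.
\end{proof}

\section{Smith Theory}

We now assume that $k$ is algebraically closed, except in \ref{disc}.

\begin{theorem}\label{linred}
Let $G$ be a linearly reductive group scheme that is not smooth. A scheme $F$ is isomorphic to the fixed point scheme of an action of $G$ on an affine space if and only if it is smooth and affine.
\end{theorem}

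\begin{proof}
We have already noted that the condition is necessary.

For the converse, $G^0$ is diagonalizable, so $T=(G^0)_\red$ is a torus. It is normal in $G$, since it is normalized by $G^0$ and by $G(k)$. The quotient $G/T$ is finite, and its identity component is diagonalizable and non-trivial. On replacing $G$ by $G/T$, we may assume that $G$ is finite and has a subgroup $H\cong\mu_p$.

By \ref{main} there is an action of $H$ on $X=\A^N$ with $X^H\cong F$. Let $X'$ be the scheme of morphisms $f\colon G\to X$ such that $f(gh)=h^{-1}f(g)$ for $h\in H$, with $G$ acting by left translation. The fixed points are the constant morphisms with value in $X^H$, so $X'^G\cong F$.

We can also describe $X'$ as the scheme of sections of $G\times^HX\to G/H$. This morphism is flat and affine, its base is Artinian, and its fibre over each $k$--point is $\A^N$. Lifting the coordinates of these fibres gives an isomorphism $G\times^HX\cong\A^N\times G/H$ over $G/H$. Hence $X'$ is an affine space.
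\end{proof}

\begin{corollary}
Suppose that every action of $G$ on an affine space has a fixed point. Then $G$ is an extension of a finite group of order prime to $p$ by a torus.
\end{corollary}

\begin{proof}
By the first example in Section 2, $G$ is linearly reductive. By \ref{linred}, it is smooth. Now apply Nagata's theorem.
\end{proof}

Next we consider free actions. According to \cite[Corollary 4.3]{symonds}, the fixed locus of an automorphism of $\A^N$ of prime order $\ell\ne p$ has the mod--$\ell$ cohomology of an affine space. In particular, it is not empty. Nothing else prevents a group scheme from acting freely.

\begin{theorem}\label{free}
For an affine group scheme $G$ the following are equivalent:
\begin{enumerate}
\item $G$ acts freely on some affine space;
\item $G(k)$ has no element of prime order $\ell\ne p$;
\item $G_\red$ is unipotent.
\end{enumerate}
If they hold and $G\subseteq\GL_n$, then $G$ acts freely on $\A^{n^2+n}$.
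\end{theorem}

\begin{proof}
We have just seen that (1) implies (2).

If $G_\red$ is not unipotent then $G(k)$ contains a non-trivial semisimple element. The closure of the group that this generates is a non-trivial smooth diagonalizable group, so it contains an element of prime order $\ell\ne p$. Thus (2) implies (3).

Assume (3) and embed $G$ in $\GL_n$. After conjugating, $G_\red$ lies in the group $U$ of upper unitriangular matrices. Let $T$ be the diagonal torus and $w_0$ the antidiagonal permutation matrix, and put $C=U\times U\cong\A^{n^2-n}$. The map $(u,u',t)\mapsto uw_0u't$ identifies $C\times T$ with the open Bruhat cell $\Omega\subseteq\GL_n$.

Left multiplication by $G_\red$ preserves $\Omega$. Since $\Omega$ is open, so does left multiplication by $G$. This action commutes with right multiplication by $T$, so it has the form
\[ g\cdot(c,t)=(g\cdot c,\ \gamma(g,c)\,t) \]
for an action of $G$ on $C$ and a morphism $\gamma\colon G\times C\to T$ that satisfies
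\[ \gamma(g'g,c)=\gamma(g',g\cdot c)\,\gamma(g,c). \]
Now $\gamma=1$ on $G_\red\times C$, so each diagonal entry of $\gamma$ differs from $1$ by a nilpotent function. Hence $\gamma^q=1$ for some power $q$ of $p$. In other words, $\gamma$ takes its values in $\mu_q^n$.

By \ref{plane}, $\mu_q^n$ acts freely on $E=(\A^2)^n$. Let $G$ act on $C\times E\cong\A^{n^2+n}$ by
\[ g\cdot(c,e)=(g\cdot c,\ \gamma(g,c)\,e). \]
If $g\in G(S)$ fixes an $S$--point $(c,e)$ then $g\cdot c=c$ and $\gamma(g,c)=1$. So $g$ fixes the point $(c,1)$ of $\GL_n(S)$, and therefore $g=1$.
\end{proof}

Because $\mu_p$ is linearly reductive, the actions in \ref{main} deform to characteristic zero, where they become actions of the constant group $\Z/p$.

\begin{corollary}\label{disc}
Let $K$ be a finite extension of $\mathbb Q_p$ that contains a primitive $p$th root of unity $\zeta$, and let $\mathfrak F$ be a smooth affine formal scheme over its ring of integers $\cO$. Then some closed unit polydisc over $K$ has an automorphism of order $p$ whose fixed locus is isomorphic to the generic fibre of $\mathfrak F$.
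\end{corollary}

\begin{proof}
Let $\pi$ be a uniformizer and $k=\cO/\pi$. By \ref{main} there is an action of $\mu_p$ on $\A^N_k$ whose fixed point scheme is the special fibre of $\mathfrak F$. By adjoining a variable of degree $1$ we may assume that it is non-trivial.

Suppose that this action has been lifted to $\cO/\pi^m$. Choose any lifting of the morphism $\mu_p\times\A^N\to\A^N$ to $\cO/\pi^{m+1}$. Its failure to be an action is a $2$--cocycle of $\mu_p$ with values in the vector fields on $\A^N_k$. The higher cohomology of $\mu_p$ vanishes, so the lifting can be corrected to an action.

In the limit we obtain a $\Z/p$--grading of $\cO\langle z_1,\dots,z_N\rangle$. The fixed point scheme is smooth over each $\cO/\pi^m$, by \cite[A.8.10]{cgp}. A smooth affine scheme has a unique smooth formal lifting, so the formal fixed point scheme is isomorphic to $\mathfrak F$.

Let $\sigma$ act on the part of degree $i$ as multiplication by $\zeta^i$. After inverting $p$, the ideal generated by the elements $\sigma f-f$ is the one generated by the elements of non-zero degree. So the fixed locus of $\sigma$ is the generic fibre of $\mathfrak F$.
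\end{proof}

\begin{remark}
By Smith Theory, an automorphism of order $p$ of the whole affine space over $\overline K$ has a mod--$p$ acyclic fixed locus. Thus \ref{disc} shows that the polydisc behaves quite differently. The construction in Section 4 adjoins many variables, and we do not know the least dimension in which a given fixed point scheme occurs.
\end{remark}

\begin{thebibliography}{99}

\bibitem{asanuma87} T. Asanuma, \emph{Polynomial fibre rings of algebras over Noetherian rings}, Invent. Math. 87 (1987) 101--127.

\bibitem{asanuma94} T. Asanuma, \emph{Non-linearizable algebraic group actions on $\A^n$}, J. Algebra 166 (1994) 72--79.

\bibitem{adww} A. Asok, A. Dubouloz, M. Wendt, T. Wittich, \emph{On biregular cancellation: reconsidering the theorem economy}, arXiv:2612.13509.

\bibitem{bbe} J. Berson, J.\,W. Bikker, A. van den Essen, \emph{Adapting coordinates}, J. Pure Appl. Algebra 184 (2003) 165--174.

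\bibitem{bew} J. Berson, A. van den Essen, D. Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. 230 (2012) 2176--2197; arXiv:0707.3151.

\bibitem{cgp} B. Conrad, O. Gabber, G. Prasad, \emph{Pseudo-reductive groups}, second edition, Cambridge University Press (2015).

\bibitem{dg} M. Demazure, P. Gabriel, \emph{Groupes alg\'ebriques}, Masson and North-Holland (1970).

\bibitem{jones} L. Jones, \emph{The converse to the fixed point theorem of P.\,A. Smith: I}, Ann. of Math. 94 (1971) 52--68.

\bibitem{kz} S. Kaliman, M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999) 53--95.

\bibitem{kambayashi} T. Kambayashi, \emph{Automorphism group of a polynomial ring and algebraic group action on an affine space}, J. Algebra 60 (1979) 439--451.

\bibitem{kp} H. Kraft, V.\,L. Popov, \emph{Semisimple group actions on the three dimensional affine space are linear}, Comment. Math. Helv. 60 (1985) 466--479.

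\bibitem{mk} N. Mohan Kumar, \emph{Complete intersections}, J. Math. Kyoto Univ. 17 (1977) 533--538.

\bibitem{openai} OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint (2026), github.com/openai/math.

\bibitem{schwarz} G.\,W. Schwarz, \emph{Exotic algebraic group actions}, C. R. Acad. Sci. Paris S\'er. I Math. 309 (1989) 89--94.

\bibitem{serre} J.-P. Serre, \emph{How to use finite fields for problems concerning infinite fields}, Contemp. Math. 487 (2009) 183--193.

\bibitem{symonds} P. Symonds, \emph{Smith Theory for algebraic varieties}, Algebr. Geom. Topol. 4 (2004) 121--131.

\end{thebibliography}

\end{document}
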